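# Global stability of Minkowski space for small initial data in unweighted Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Einstein vacuum equations in $3+1$ dimensions, Minkowski space is known to be stable under perturbations that are small in norms with weights centred at one point. We prove stability under a translation-invariant hypothesis. There are $p>1$ and $N$ such that maximal data with $\|(\partial g_0,k_0)\|_{H^N}+\|(\mathrm{Ric}(g_0),\nabla k_0)\|_{L^p}$ small have a causally geodesically complete development, with uniformly bounded Sobolev norms, uniform decay and modified scattering. The same holds if the radiative part of the data is small in $H^N\cap L^q$ with $q<4/3$, or is spread over infinitely many centres in arbitrary position. The proof combines a null structure forced by rotation invariance with weighted estimates that can be averaged over the centre of the weight.

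## 1. Introduction

### 1.1. Main results and remarks

We study the Cauchy problem for
$$\mathbf{Ric}(\mathbf g)=0,\qquad \mathbf g=-n^2dt^2+g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad x\in\mathbb R^3.\tag{1.1}$$
Let $k$ be the second fundamental form of the slices, $\nabla$ the connection of $g$, $\partial$ the flat spatial gradient, $D=-i\partial$, and $I$ the Euclidean metric. The slices will be maximal, so the constraints read
$$\mathrm{tr}_gk=0,\qquad \nabla^jk_{ij}=0,\qquad R(g)=|k|_g^2.\tag{1.2}$$
The spatial coordinates will be harmonic:
$$\Gamma^l:=g^{ij}\Gamma^l_{ij}=0.\tag{1.3}$$
Let $\mathbb P$ be the flat orthogonal projection onto transverse traceless (TT) symmetric tensors. With $h=g-I$, the radiative part of the field is
$$w=\mathbb P(|D|h+2ik).\tag{1.4}$$

**Theorem 1.1.** *For every $\sigma\in(0,1)$ there are $p>1$, an integer $N$ and $\varepsilon_0>0$ with the following property. Let $(g_0,k_0)$ solve (1.2) on $\mathbb R^3$, with $g_0-I\in L^6$ and*
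$$\|(\partial g_0,k_0)\|_{H^N}+\|\mathrm{Ric}(g_0)\|_{L^p}+\|\nabla k_0\|_{L^p}\le\varepsilon\le\varepsilon_0.\tag{1.5}$$
*Then the maximal globally hyperbolic development is causally geodesically complete. It is covered by coordinates $(t,x)\in\mathbb R\times\mathbb R^3$ in which (1.1)–(1.3) hold and*
$$\|(\partial g,k,\partial n,\partial\beta)(t)\|_{H^N}\le C\varepsilon,\tag{1.6}$$
$$\|(g-I,n-1,\beta)(t)\|_{W^{2,\infty}}+\|k(t)\|_{W^{1,\infty}}\le C\varepsilon\langle t\rangle^{-\sigma}.\tag{1.7}$$
*Moreover, there is a real phase $\Theta(t,\xi)$ such that $e^{-it|D|-i\Theta(t,D)}w(t)$ converges in $H^{N-1}$ as $t\to\pm\infty$.*

This will follow from a more flexible statement.

**Theorem 1.2.** *Let $\frac12<\mu_0<1$, $0<\sigma<\mu_0$ and $q=2/(1+\mu_0)$. There are $p\in(1,q)$, $N$ and $\varepsilon_0>0$ with the following property. Let $(g_0,k_0)$ solve (1.2)–(1.3), with $g_0-I\in L^6$. Suppose that its radiative part can be written as $w_0=f+f'+\sum_jf_j$ with*
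$$\|(\partial g_0,k_0)\|_{H^N}+\|\partial f\|_{L^p}+\|f'\|_{L^q}+\sum_j\|\langle x-y_j\rangle^{\mu_0}f_j\|_{L^2}\le\varepsilon\le\varepsilon_0\tag{1.8}$$
*for some points $y_j\in\mathbb R^3$. Then all conclusions of Theorem 1.1 hold.*

**Remark 1.1.** Condition (1.5) singles out no origin and imposes no rate of decay. It matters that $p>1$, because the curvature $\sim M|x|^{-3}$ produced by a positive mass is not integrable.

**Remark 1.2.** Our $p$ is close to $1$ and our $N$ is large. We do not prove stability under smallness in $H^N$ alone. Nor do our theorems contain those of [B, S1, S2], which allow slowly decaying data of infinite mass.

### 1.2. Applications of main results

By Lemma A.2, every small complex TT tensor $w_0\in H^N$ is the radiative part of a unique small solution of (1.2)–(1.3). Theorem 1.2 therefore gives the following.

**Corollary 1.3.** *The data determined by $w_0$ have a complete development in each of the following cases.*

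*(A) $w_0$ is small in $H^N\cap L^q$, where $1\le q<4/3$ and $N=N(q)$.*

*(B) $w_0=\sum_j\varphi_j(\cdot-y_j)$ and $\sum_j(\|\varphi_j\|_{H^N}+\|\langle x\rangle^{\mu_0}\varphi_j\|_{L^2})$ is small, where $\mu_0>1/2$. The threshold depends on neither the number nor the position of the centres.*

For example, (A) covers $w_0=\varepsilon\sum_jj^{-4/5}\varphi(\cdot-y_j)$ for a Schwartz TT tensor $\varphi$ and any $1$-separated points $y_j$, however sparse.

### 1.3. Previous results

- **Stability of Minkowski space.** The first proof is due to Christodoulou and Klainerman [CK]. Other approaches include [LR, HV, IP, LOW]. The decay assumptions were lowered by Bieri [B] and Shen [S1, S2]; see the survey [S3]. To our knowledge, all of these results use weights centred at one point, whose strength grows with the number of derivatives.

- **Several centres.** Anderson and Pasqualotto [AP] treat wave systems with the classical null condition and data near finitely many points. Their threshold depends on the number of points and on the ratios of their distances. They name the Einstein equations as a goal.

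- **Weak decay.** The unweighted $L^p$–$L^q$ method [KP] needs a cubic nonlinearity in three dimensions. For cubic systems, Gao, Li and Yin [GLY] obtain global solutions with any weight $\langle x\rangle^\mu$, $\mu>0$. Their paper is our starting point. For quadratic quasilinear null forms, the weight is $\langle x\rangle^2$ in [PS] and $\langle x\rangle^{1+\mu}$ for the Chaplygin gas in [GY]. Global results without localization are known for cubic Schrödinger flows and gravity water waves [IT, IPT].

### 1.4. Sketch of the proofs

In the gauge (1.2)–(1.3), the equations reduce to a half-wave equation for $w$ coupled to an elliptic system. The use of TT variables goes back to [ADM], and null forms in an elliptic gauge were exploited in [KRS]. Here the null structure comes from conservation of helicity: $\pm2\pm2\pm2$ is never $0$ or $\pm1$. Hence the quadratic interactions vanish to second order at collinear frequencies, and a normal form [Sh] is possible.

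The nonlinearity is then viewed as a linear operator acting on one factor. If a linear operator is bounded with the weight $\langle x-y\rangle$, uniformly in $y$, it is bounded with the weight $(\int\langle x-y\rangle^{-2}d\mathfrak m(y))^{-1/2}$ for every probability measure $\mathfrak m$. We adapt $\mathfrak m$ to the data and propagate the power $\mu\in(\frac12,1)$ of this weight.

Decay comes from a localized dispersive estimate that is linear in the radius of the support, as in the Huygens-type estimates of [GLY, §3.1]. After the normal form, an interaction at frequency $\nu$ has norm about $t^{-1}(\nu t)^{1-2\mu}$ without weight, and about $t^{-1}$ with the full weight. By interpolation it is integrable in time when $\nu\ge t^{-1+c}$.

The lower frequencies carry the long-range effect of the mass, and we put them into the linear propagator. The normal form is applied one frequency at a time, as in Tao's renormalization of wave maps [T]. The top norm is controlled by a modified energy in the spirit of [HITW].

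Sections 2 and 3 contain the multilinear and linear estimates, and Section 4 the a priori estimates. The theorems are proved in Sections 5 and 6. Appendix A records the local theory.

### 1.5. Notations

- $\|\cdot\|$ is the $L^2(\mathbb R^3)$ norm, $\omega=\xi/|\xi|$, and $\Omega_z=e^{iz\cdot D/|D|}$.
- $\mathcal R$ is any matrix multiplier that is smooth away from $0$ and homogeneous of degree $0$.
- $\lambda,\nu,\kappa,\Lambda$ are dyadic, and $f_\lambda=P_\lambda f$ is a radial homogeneous Littlewood–Paley decomposition. $\mathcal D_\kappa$ is the grid of dyadic cubes of side $1/\kappa$.
- In the proofs the initial time is $1$. Always $T\ge1$ is dyadic, $t\in[T,2T]$, and $\theta_\lambda=\min\{1,(\lambda T)^{-1}\}$. Frequency cutoffs are rounded to dyadic numbers.
- We fix $\max\{\frac12,\sigma\}<\mu<\mu_0$, and then choose in turn
$$\gamma=(2\mu-1)(1-\mu)\gg c\gg\delta\gg\eta\gg1/N\gg\varepsilon_1.$$
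We set $s=\frac12-\delta$ and $\delta_1=\gamma\delta/10$, and take $\eta\ll\delta_1$. Note that $\mu+\gamma<\min\{1,3\mu-1\}$.
- $A\lessapprox B$ means $A\lesssim T^{C\eta}B$ with an absolute exponent $C$. This absorbs powers of $\log T$.

## 2. Preliminaries

### 2.1. Averaged weights

Fix a probability measure $\mathfrak m$ on $\mathbb R^3$. No constant will depend on it. Set
$$\rho_\lambda(x)=\Big(\int\langle\lambda(x-y)\rangle^{-2}d\mathfrak m(y)\Big)^{-1/2},\qquad \varrho_\lambda=\rho_{\lambda\theta_\lambda}^{\,\mu}.$$
For $\nu\le\lambda$,
$$1\le\rho_\nu\le\rho_\lambda\le(\lambda/\nu)\rho_\nu,\qquad \rho_\lambda(x+x')\le2\langle\lambda x'\rangle\rho_\lambda(x).\tag{2.1}$$
Define
$$\|f\|_{Z^\alpha}^2=\sum_\lambda\lambda^{-2s}\|\rho_\lambda^\alpha f_\lambda\|^2,\qquad X=Z^0=\dot H^{-s},\qquad Z=Z^\mu.$$
Let $B_y$ be the space $Z^1$ for the point mass at $y$. Its norm is equivalent to $\||\xi|^{-s}\hat f\|+\||\xi|^{1-s}\partial_\xi(e^{iy\cdot\xi}\hat f)\|$.

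**Lemma 2.1.** *Consider a linear estimate between $L^2$ spaces with weights $\langle\kappa(x-y)\rangle$, where $\kappa$ may depend on the space and on the dyadic frequency. If the operator and the constant are independent of $y$, the estimate also holds with the weights $\rho_\kappa$. Moreover $Z=[X,Z^1]_\mu$. In particular,*
$$\|A\|_{Z\to Z}\lesssim\|A\|_{X\to X}^{1-\mu}\sup_y\|A\|_{B_y\to B_y}^\mu,\qquad \|\varrho_\lambda\Omega_zf_\lambda\|\lesssim\langle\theta_\lambda z\rangle\|\varrho_\lambda f_\lambda\|.\tag{2.2}$$

*Proof.* By (2.1), our spaces are retracts of weighted $L^2$ spaces on $2^{\mathbb Z}\times\mathbb R^3$. The dual estimate has the form
$$\int\langle\kappa(x-y)\rangle^{-2}|A^*G|^2\le C\int\langle\kappa'(x-y)\rangle^{-2}|G|^2.$$
Integrate it against $d\mathfrak m(y)$ and dualize again. The interpolation statement is the Stein–Weiss theorem. For the last inequality, use $|\partial_\xi(z\cdot\omega)|\lesssim|z|/\lambda$. ∎

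### 2.2. A product estimate

For $F$ of frequency $\approx\lambda$ and $0\le\alpha\le1$, put $q_\alpha=2/(1-\alpha)$ and
$$[F]_\alpha=\|F\|+\sup_{\kappa\le\lambda}\theta_\kappa^{-\alpha}\big\|\,\|F\|_{L^2(Q)}\big\|_{\ell^{q_\alpha}(Q\in\mathcal D_\kappa)},\qquad [F]^*_\alpha=[\varrho_\lambda F]_\alpha.$$
Up to constants these norms increase with $\alpha$, and
$$[F]_\alpha\lesssim\theta_\lambda^{-\alpha}\|F\|,\qquad \|F\|_{L^\infty}\lesssim\lambda^{3/2}\theta_\lambda^\alpha[F]_\alpha.\tag{2.3}$$
A translation by $y/\lambda$ changes them by a factor $O(\langle y\rangle)$. Hence smooth multipliers adapted to the frequency $\lambda$ are bounded in them.

**Lemma 2.2.** *Let $F,G$ have frequencies $\lambda_1\lesssim\lambda_2$, and let $\nu=\min\{\lambda,\lambda_1\}$. Then*
$$[P_\lambda(FG)]_{(\alpha+\alpha'-1)_+}\lesssim\nu^{3/2}\theta_\nu^{\min\{1,\alpha+\alpha'\}}[F]_\alpha[G]_{\alpha'}.$$
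*The same holds with a star on the left side and on $G$.*

*Proof.* Let $\kappa'\le\kappa$ and $\alpha_1\le\alpha$. Hölder's inequality on each cube of $\mathcal D_{\kappa'}$ gives
$$\|F\|_{\ell^{q_\alpha}(\mathcal D_{\kappa'})\,\ell^{q_{\alpha_1}}(\mathcal D_\kappa)L^2}\le\theta_\kappa^{\alpha_1}\theta_{\kappa'}^{\alpha-\alpha_1}[F]_\alpha.\tag{2.4}$$
For $Q\in\mathcal D_\nu$, Bernstein's inequality at the lowest frequency bounds $\|P_\lambda(FG)\|_{L^2(Q)}$ by $\nu^{3/2}\|F\|_{L^2(Q)}\|G\|_{L^2(Q)}$, up to rapidly convergent sums over translates of $Q$. If $\alpha+\alpha'\le1$, then $\ell^{q_\alpha}\cdot\ell^{q_{\alpha'}}\subset\ell^2$, and we are done.

Otherwise let $\alpha''=\alpha+\alpha'-1$, so that $1/q_{\alpha''}=1/q_\alpha+1/q_{\alpha'}$. Choose $\alpha_1\le\alpha$ and $\alpha_1'\le\alpha'$ with $\alpha_1+\alpha_1'=1$. The first case gives the $L^2$ bound.

For $\kappa\le\nu$, apply (2.4) on the grids $(\mathcal D_\kappa,\mathcal D_\nu)$ to both factors, with $\alpha_1$ and $\alpha_1'$. This gives $\nu^{3/2}\theta_\nu\theta_\kappa^{\alpha''}$.

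For $\nu<\kappa\le\lambda$, the factor $F$ has frequency $\nu$. Its norm in $\ell^{q_\alpha}(\mathcal D_\nu)L^\infty$ is $\lesssim\nu^{3/2}\theta_\nu^\alpha[F]_\alpha$. By (2.4), the norm of $G$ in $\ell^{q_{\alpha'}}(\mathcal D_\nu)\ell^{q_{\alpha''}}(\mathcal D_\kappa)L^2$ is $\lesssim\theta_\kappa^{\alpha''}\theta_\nu^{1-\alpha}[G]_{\alpha'}$. The product is as required.

Finally, (2.1) allows us to move $\varrho_\lambda$ through $P_\lambda$ and onto $G$. ∎

### 2.3. Symbols and the null structure

A symbol supported on $\xi_0+\xi_1+\xi_2=0$, $|\xi_l|\approx\lambda_l$, defines a trilinear form, or equivalently a bilinear operator. We call its three arguments *legs*. Put
$$\nu=\min\lambda_l,\qquad\Lambda=\max\lambda_l,\qquad\zeta=\frac{\xi_1\times\xi_2}{\nu\Lambda}.$$
A symbol is *regular of size $M$* if its derivatives of order $\le100$ in the variables $(\xi_{\min}/\nu,\xi_{\max}/\Lambda)$ are $O(M)$. It has *size $M$ and aperture $\phi$* if it is a sum of boundedly many terms $mK(\zeta/\phi)$. Here $m$ is regular of size $M$, and $K$ lies in a fixed finite subset of $C_c^\infty(\mathbb R^3)$.

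**Lemma 2.3.** *Take a symbol of size $M$ and aperture $\phi$. Choose any two legs $i,j$, and let $r=\lambda_i\lambda_j/(\nu\Lambda\phi)$. The form is a superposition of pointwise products in which*

- *each leg $l$ is smoothly cut off to its frequency and translated by some $y_l/\lambda_l$, and*
- *the legs $i,j$ are also acted on by $\Omega_{\pm z}$.*

*After integration in $y$ against $\langle y\rangle^{10}$, the superposing measure is bounded either by $C_dMr^{-3}\langle z/r\rangle^{-d}dz$ for every $d$, or by $CM$ times the point mass at $z=0$. The latter holds for regular symbols.*

*Proof.* For regular symbols this is Fourier inversion. If $r\lesssim1$, then $K(\zeta/\phi)$ is regular. If $r\gg1$, then on its support $|\omega_j\mp\omega_i|\lesssim1/r$ for exactly one sign. Up to a sign,
$$\frac\zeta\phi=\frac{|\xi_i||\xi_j|}{\lambda_i\lambda_j}\,\omega_i\times r(\omega_j\mp\omega_i).$$
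So $K(\zeta/\phi)$ is a sum of two fixed test functions of $(\xi_i/\lambda_i,\ \xi_j/\lambda_j,\ r(\omega_j\mp\omega_i))$. Apply Fourier inversion to them. ∎

**Lemma 2.4.** *Let $m$ be regular of size $M$, with bounds on derivatives of all orders. Suppose that it acts on three symmetric tensors, contains $\mathbb P$ on each leg, and is $SO(3)$-invariant. Let $\Phi=\pm|\xi_0|\pm|\xi_1|\pm|\xi_2|$ and $0<\phi_0\le1$. Then*
$$m=m^\flat-i\Phi m^\sharp.$$
*Here $m^\flat$ has size $\phi_0^2M$ and aperture $\phi_0$. The symbol $m^\sharp$ is a sum of $O(\log(2/\phi_0))$ symbols of size $M/\nu$, with apertures $2^j\phi_0$, $j\ge0$. If the two highest frequencies have the same sign in $\Phi$, the size improves to $M/\Lambda$.*

*Proof.* Suppose that the $\xi_l$ lie on one line. The rotation by $\pi/2$ about this line acts as $-1$ on each of the three TT spaces. Hence $m=-m=0$ there.

At such a point, the first derivatives of $m$ therefore also contain $\mathbb P$ on each leg. The rotation by $\pi$ fixes the TT spaces and reverses displacements orthogonal to the line. So the derivatives in these directions vanish. Those along the line vanish too, since the configuration stays collinear. Thus $m$ vanishes to second order on $\{\zeta=0\}$. Taylor's formula gives $m=\sum m_{ab}\zeta_a\zeta_b$, with $m_{ab}$ regular of size $M$.

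Heron's formula states that
$$\prod_{\pm,\pm}(|\xi_0|\pm|\xi_1|\pm|\xi_2|)=-4\nu^2\Lambda^2|\zeta|^2.$$
Two of the factors are regular of size $\nu$. The other two, in which the highest frequencies have the same sign, are regular of size $\Lambda$. Hence $|\zeta|^2/\Phi$ is regular of size $1/\nu$, or of size $1/\Lambda$ in the second case. It remains to split dyadically in $|\zeta|$ and to keep the part $|\zeta|\lesssim\phi_0$ as $m^\flat$. ∎

## 3. Weighted linear estimates

### 3.1. The modified propagator

Let $\mathsf q_j(\xi)$ be finitely many real symbols, smooth away from $0$ and homogeneous of degree $1$. Let $a_j(t,x)$ be real functions with
$$\|P_\nu a_j(t)\|\lesssim\varepsilon_1\nu^{s-1}.\tag{3.1}$$
Fix a large dyadic $T_0$. For $t\in[T,2T)$ and $T\ge T_0$, set
$$\nu_0=T^{-1+c},\qquad\tilde a_j=P_{\le\nu_0}a_j,\qquad\tilde{\mathsf q}_j(D)=\mathsf q_j(D)\sum_{T^{-4c}<\lambda\le T^\eta}P_\lambda,$$
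$$V=\tfrac12\sum_j\big(\tilde a_j\tilde{\mathsf q}_j(D)+\tilde{\mathsf q}_j(D)\tilde a_j\big).$$
For $T<T_0$ set $\tilde a_j=0$ and $V=0$. Define the propagator and the associated norms by
$$\partial_t\mathcal W=i(|D|+V)\mathcal W,\qquad\mathcal W(1)=e^{i|D|},$$
$$\|u\|_{Z(t)}=\|\mathcal W(t)^{-1}u\|_Z,\qquad\|u\|_{B_y(t)}=\|\mathcal W(t)^{-1}u\|_{B_y}.$$
For each centre $y$ we introduce the Dollard-type phase
$$\Theta_y(t,\xi)=\int_1^t\sum_j\tilde a_j(t',y-t'\omega)\,\tilde{\mathsf q}_j(t',\xi)\,dt',\qquad\Psi_y=-y\cdot\xi+t|\xi|+\Theta_y.$$
By (3.1), $\|\widehat{\tilde a_j}\|_{L^1}\lesssim\varepsilon_1\nu_0^{1-\delta}\le\varepsilon_1T^{-1+2c}$. Each derivative in $\omega$ costs $T\nu_0=T^c$. Therefore
$$|\partial_\xi^\alpha\Theta_y|\lesssim\varepsilon_1t^{(2+|\alpha|)c}|\xi|^{1-|\alpha|}\le\varepsilon_1t|\xi|^{1-|\alpha|},\qquad|\alpha|\le200.\tag{3.2}$$

**Lemma 3.1.** *The operator $e^{-i\Psi_y(t,D)}\mathcal W(t)$ is an isomorphism $X\to X$ and $B_y\to B_0$, uniformly in $t$ and $y$. If (3.1) holds for all $t$, it converges strongly on $X$ as $t\to\infty$.*

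*Proof.* Translate so that $y=0$, and write $\Psi=\Psi_0$. The function $F=e^{-i\Psi}\widehat{\mathcal Wf}$ solves $\partial_tF=i\mathcal AF$. The operator $\mathcal A$ is self-adjoint on $L^2$, and up to a constant
$$\mathcal AF(\xi)=\sum_j\int\widehat{\tilde a_j}(\xi')\big[m_jF(\xi-\xi')-m_j^0F(\xi)\big]d\xi',$$
$$m_j=\tfrac12\big(\tilde{\mathsf q}_j(\xi)+\tilde{\mathsf q}_j(\xi-\xi')\big)e^{i\Psi(\xi-\xi')-i\Psi(\xi)},\qquad m_j^0=\tilde{\mathsf q}_j(\xi)e^{-it\xi'\cdot\omega}.$$
On the support, $|\xi'|\lesssim T^{-1+c}$ and $T^{-4c}\lesssim|\xi|\lesssim T^\eta$.

By (3.2) and Taylor's formula, $m_j-m_j^0$ and its $\xi$-gradient are $O(T^{-1+Cc})$. The function $m_j^0$ and its gradient are $O(T^{Cc})$. We also have $\|F(\cdot-\xi')-F\|\le|\xi'|\|\partial F\|$, with norms taken over the relevant annuli. Consequently
$$\||\xi|^{-s}\mathcal AF\|+\||\xi|^{1-s}[\partial_\xi,\mathcal A]F\|\lesssim\varepsilon_1T^{-2+Cc}\|\check F\|_{B_0}.$$
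Similarly, $[|\xi|^r,\mathcal A]|\xi|^{-r}$ has norm $O(\varepsilon_1T^{-2+Cc})$ on $L^2$ for $r=-s$ and $r=1-s$.

These bounds are integrable in time. Energy estimates in both time directions give the first claim. They also give convergence in $X$ for $f\in B_0$, and $B_0$ is dense in $X$. ∎

Define $J_y$ by $\widehat{J_yu}=|\xi|(\partial_\xi-i\partial_\xi\Psi_y)\hat u$. Lemma 3.1 shows that
$$\|u\|_{B_y(t)}\approx\|u\|_X+\|J_yu\|_X.\tag{3.3}$$
Since $|\partial_\xi\Psi_y+y|\lesssim T$, we obtain $\|u_\lambda\|_{B_y(t)}\lesssim\lambda^{-s}\theta_\lambda^{-1}\|\langle\lambda\theta_\lambda(x-y)\rangle u_\lambda\|$. Lemma 2.1 then yields
$$\|u\|_{Z(t)}\lesssim\sum_\lambda\lambda^{-s}\theta_\lambda^{-\mu}\|\varrho_\lambda u_\lambda\|.\tag{3.4}$$

### 3.2. Localized dispersive and Strichartz estimates

**Theorem 3.2.** *For all $\lambda$ we have $\|\varrho_\lambda u_\lambda\|\lesssim\lambda^s\|u\|_{Z(t)}$. Moreover, there is $c_*>0$ such that the following holds. If $\lambda\lesssim T^\eta$, $|z|\le c_*\lambda T$ and $0\le\tau\le\tau_0\le T$, then $u^{\tau,z}=\Omega_ze^{i\tau|D|}u_\lambda$ satisfies*
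$$[u^{\tau,z}]_1\lessapprox\lambda^s\|u\|_{B_y(t)},\qquad[u^{\tau,z}]_\mu^*\lessapprox\lambda^s\|u\|_{Z(t)},\tag{3.5}$$
$$\|u^{\tau,z}\|_{L^2_\tau([0,\tau_0];L^\infty)}\lessapprox\lambda^{1+s-\mu/2}(\tau_0^{1/2}/T)^\mu\|u\|_{Z(t)}.\tag{3.6}$$

*Proof.* Let $y=0$ and $\lambda^s\|u\|_{B_0(t)}=1$. By Lemma 3.1,
$$u^{\tau,z}=e^{i\varphi(D)}F,\qquad\varphi=(t+\tau)|\xi|+\Theta_0+z\cdot\omega,$$
where $F$ has frequency $\lambda$ and $\|\langle\lambda x\rangle F\|\lesssim1$. Since $|\partial\varphi|\lesssim T$, we have $\|\langle\lambda\theta_\lambda x\rangle u^{\tau,z}\|\lesssim1$ for every $\lambda$. We claim that
$$\|\langle x/T\rangle u^{\tau,z}\|_{L^2(Q)}\lessapprox(\kappa T)^{-1}\qquad\text{for }Q\in\mathcal D_\kappa,\quad 1/T\le\kappa\le\lambda.\tag{3.7}$$

Let $d=\mathrm{dist}(0,Q)$. The part of $F$ in $|x|\ge T+d/2$ has norm $\lesssim(\lambda(T+d))^{-1}$, which suffices. Call the remaining part $F'$. If $d\gg T$, its contribution is $O((\lambda d)^{-5})$ by nonstationary phase.

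Let $d\lesssim T$. After a finite partition of the annulus $|\xi|\approx\lambda$, we may assume $|\xi_3|\approx\lambda$. By (3.2), for fixed $\xi_3$ the Hessian of $\varphi$ in $(\xi_1,\xi_2)$ is definite and of size $T/\lambda$. Two-dimensional stationary phase and Plancherel's theorem in $x_3$ give a bound $C\lambda/T$ from $L^1_{x_1,x_2}L^2_{x_3}$ to $L^\infty_{x_1,x_2}L^2_{x_3}$. By Cauchy–Schwarz,
$$\|F'\|_{L^1_{x_1,x_2}L^2_{x_3}}\lesssim\lambda^{-1}\log^{1/2}(2+\lambda T).$$
Since $Q$ has cross-section $\kappa^{-2}$, (3.7) follows.

This proves the first bound in (3.5). Next apply Lemma 2.1 to the weighted $L^2$ bound, and to (3.7) for each fixed $Q$. Interpolating with the trivial bound from $X$ to $\ell^2L^2$ gives the first assertion and the second bound in (3.5).

By (2.3), the same argument bounds the left side of (3.6) by $\lessapprox\tau_0^{1/2}\lambda^{3/2+s}\theta_\lambda\|\mathcal W^{-1}u\|_{Z^1}$. We interpolate this with the logarithmic endpoint Strichartz estimate (see [GLY, §2.2])
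$$\|e^{i\tau|D|}f_\lambda\|_{L^2([0,T];L^\infty)}\lesssim\lambda\log^{1/2}(2+\lambda T)\|f_\lambda\|\tag{3.8}$$
and obtain (3.6). ∎

**Remark 3.1.** Whenever Theorem 3.2 is applied to a leg of frequency $\lambda$ in Lemma 2.3, we will have $r\lesssim T^{-\delta/8}\lambda T$. The region $|z|>c_*\lambda T$ then has relative mass $O(T^{-100})$. It is controlled by (2.2) and (2.3), and we will not mention it again.

### 3.3. Weighted estimates for paraproducts

A *paraproduct of scale $\nu$* is an operator
$$Au=\sum_{\nu\ll\lambda\lesssim T^\eta}\mathcal B_\lambda(F,u_\lambda),$$
where $F$ has frequency $\nu$ and the bilinear operators $\mathcal B_\lambda$ have symbols of size $M$. We require that either the symbols are regular, or $\nu>\nu_0$ and their aperture is at least $\theta_\nu^{1/2}$. Put
$$|A|_\alpha=M\nu^{3/2}[F]_\alpha,\qquad|A|^+_\mu=M\nu^{3/2}\sup_{|z|\le c_*\nu T}[\Omega_zF]_\mu.$$

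**Lemma 3.3.** *As operators on $Z(t)$:*

1. $\|A\|\lesssim\theta_\nu^{-1}|A|_0$.
2. *If $\nu>\nu_0$, then $\|A\|\lessapprox\theta_\nu^\gamma|A|_{2\mu-1}$.*
3. *If $\nu>\nu_0$ and $A'$ is a regular paraproduct of scale $\nu'\le\nu$, then*
$$\|AA'\|+\|A'A\|\lessapprox\theta_{\nu'}\theta_\nu^\gamma|A|^+_\mu|A'|_\mu.$$

*Proof.* Write $\theta=\theta_\nu$ and $\theta'=\theta_{\nu'}\ge\theta$. Differentiate $\widehat{Au}(\xi)$ while keeping the frequency $\xi'$ of $F$ fixed. The operator $|\xi|\partial_\xi$ costs at most $\theta^{-1/2}$ on the symbol. By (3.2), the factor $|\xi|(\partial\Psi_y(\xi)-\partial\Psi_y(\xi-\xi'))$ is regular of size $T\nu\le\theta^{-1}$. Therefore
$$J_yA=A_1J_y+\theta^{-1}A_2,\tag{3.9}$$
where $A_1,A_2$ have the same form, the same $F$ and the same size as $A$.

Use Lemma 2.3 with $\Omega_z$ on the two high legs. Lemma 2.2 and (3.5) give
$$\|A\|_{X\to X}\lesssim\theta^\alpha|A|_\alpha,\qquad\text{and, if }\nu>\nu_0,\qquad\|A\|_{B_y(t)\to X}\lessapprox\theta|A|_0.$$
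In the second bound only $O(\log T)$ frequencies $\lambda$ occur. By (3.3) and (3.9), the norm of $A$ on $B_y(t)$ is $\lesssim\theta^{-1}|A|_0$ in general, and $\lessapprox|A|_0$ if $\nu>\nu_0$. Claims 1 and 2 now follow from (2.2).

For claim 3, normalize $|A|_\mu^+=|A'|_\mu=1$. Both compositions have norm $\lesssim(\theta\theta')^\mu\le\theta'\theta^{2\mu-1}$ on $X$.

We next show that they have norm $\lessapprox\theta\theta'$ from $B_y(t)$ to $X$. In $AA'$, put $\Omega_z$ on $F$ and on the output. In $A'A$, put it on $F$ and on $u$. Then apply Lemma 2.2 with $(\alpha,\alpha')=(\mu,1)$ to the inner product and with $(\mu,\mu)$ to the outer one.

Applying (3.9) twice, the norms on $B_y(t)$ are
$$\lessapprox(\theta\theta')^\mu+(\theta^{-1}+\theta'^{-1})\theta\theta'\lesssim\theta'.$$
We conclude by (2.2). ∎

## 4. A priori estimates

### 4.1. Reformulation of the equations

Under (1.2)–(1.3), the equations (1.1) become
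$$\begin{aligned}
&\partial_tg=-2nk+\mathcal L_\beta g,\qquad\partial_tk_{ij}=-\nabla_i\nabla_jn+n(R_{ij}-2k_{il}k^l_j)+\mathcal L_\beta k_{ij},\\
&g^{ab}\partial_a\partial_bn=|k|^2n,\qquad g^{ab}\partial_a\partial_b\beta^l=2k^{jl}\partial_jn-2nk^{ij}\Gamma^l_{ij}.
\end{aligned}\tag{4.1}$$
Here $R_{ij}+\frac12g^{ab}\partial_a\partial_bg_{ij}$ is quadratic in $\partial g$. All coefficients are polynomials in $\psi^0=(h,g^{-1}-I,n-1,\beta)$.

Let $\psi$ collect the monomials in $\psi^0$ of degrees between $1$ and a large fixed number. Set
$$u^0=(\partial\psi^0,k),\qquad U=(u^0,\psi\otimes u^0).$$
Then $\partial\psi$ is linear in $U$, so $\psi=|D|^{-1}\mathcal RU$. We write $\mathcal Q$ for any symmetric bilinear operator that is a finite sum of terms
$$\mathcal R(U\cdot U),\qquad|D|\mathcal R(|D|^{-1}\mathcal RU\cdot U).$$

By (1.2), (1.3) and (4.1), each of
$$\Delta\,\mathrm{tr}\,h,\quad|D|\,\mathrm{div}\,h,\quad|D|\,\mathrm{tr}\,k,\quad\mathrm{div}\,k,\quad\Delta n,\quad\Delta\beta,\quad|D|(\partial g^{-1}+\partial h),\quad|D|(\psi\otimes u^0)$$
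has the form $\mathcal Q(U,U)$, where traces and divergences are flat. For a symmetric tensor $S$ we have $S-\mathbb PS=\mathcal R(\mathrm{tr}\,S,|D|^{-1}\mathrm{div}\,S)$. Also $\mathbb P$ annihilates $\partial^2n$ and $\mathcal L_\beta I$. Hence
$$U=Lw+E,\qquad E=|D|^{-1}\mathcal Q_1(U,U),\qquad(\partial_t-i|D|)w=\mathcal N:=\mathcal Q_2(U,U).\tag{4.2}$$
Here $Lw=L_+w+L_-\bar w$ is obtained from $U$ by replacing $\partial h,\partial g^{-1},k$ by $\partial\mathbb Ph,-\partial\mathbb Ph,\mathbb Pk$, and all other components by $0$.

We have $L_\pm=\mathcal R\mathbb P$ and $\mathcal Q_2=\mathbb P\mathcal Q_2$, and all these operators commute with rotations. Thus Lemma 2.4 applies to $\mathcal Q_2(Lw,Lw)$. Sobolev's and Bernstein's inequalities give
$$\||D|^{-1}\mathcal Q(F,G)\|_{H^j}\lesssim\|F\|_{H^j}\|G\|_{H^N}\quad(j=0,N),\qquad\|P_\lambda\mathcal Q(F,G)\|\lesssim\lambda^{3/2}\|F\|\|G\|.\tag{4.3}$$
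In particular $\|U\|_{H^N}\approx\|(\partial h,k)\|_{H^N}\approx\|w\|_{H^N}$ for small solutions.

A *piece* $P_\lambda\mathcal Q(F_{\lambda_1},G_{\lambda_2})$ with $\lambda_1\le\lambda_2$ is called *low-high* if $\lambda_1\le2^{-10}\lambda_2$, and *high-high* otherwise. Its symbol is regular, of size $\lambda/\lambda_1$ in the first case and of size $1$ in the second.

We need the leading part of the low-high pieces of $\mathcal N$ with high input $Lw$. Substitute $h=|D|^{-1}\mathrm{Re}\,w$ and $k=\frac12\mathrm{Im}\,w$ for the high input in (4.1). Modulo regular symbols of size $1$, these pieces are those of
$$i\sum_ja_j\mathsf q_j(D)w+\frac i2\,n(g^{-1}-I)^{ab}\frac{D_aD_b}{|D|}\bar w,\tag{4.4}$$
where
$$\sum_ja_j\mathsf q_j(\xi)=\tfrac12(n-1)|\xi|+\tfrac12(ng^{-1}-I)^{ab}\frac{\xi_a\xi_b}{|\xi|}+\beta\cdot\xi.$$
We use these real $a_j$ and $\mathsf q_j$ to define $V$.

In the rest of this section we assume that, on some interval $[1,t^*]$,
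$$\|U\|_{H^N}+\|w\|_X+\|w\|_{Z(t)}\le\varepsilon_1.\tag{4.5}$$
The first two bounds and (4.3) imply $\|U_\nu\|\lesssim\varepsilon_1\nu^s$. So (3.1) holds and Section 3 applies. All time intervals below are intersected with $[1,t^*]$.

### 4.2. Estimates for the quadratic terms

Let $\mathcal Q^>$ be the sum of the pieces of $\mathcal Q$ with $\lambda_2>T^\eta$.

**Lemma 4.1.** *For all $\lambda$,*
$$\|\varrho_\lambda P_\lambda\mathcal Q^>(U,U)\|\lesssim\varepsilon_1^2\lambda^{3/2}\langle\lambda\rangle^{-10}T^{-10}.\tag{4.6}$$
*For $\lambda\lesssim T^\eta$,*
$$[U_\lambda]_\mu^*\lessapprox\varepsilon_1\lambda^s,\qquad[E_\lambda]^*_{2\mu-1}+\lambda^{-1}[\mathcal N_\lambda]^*_{2\mu-1}\lessapprox\varepsilon_1^2\lambda^{1/2}\theta_\lambda^{1-\delta}.\tag{4.7}$$

*Proof.* For $\alpha\in\{0,\mu\}$, let $\|F\|_{Y_\alpha}=\sup_\lambda\lambda^{-s}\theta_\lambda^{-\alpha}\|\varrho_\lambda F_\lambda\|$. Placing the weight on $F$, we find
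$$\sum_{\lambda_1\lesssim\lambda_2}\|\varrho_\lambda P_\lambda\mathcal Q(F_{\lambda_1},G_{\lambda_2})\|\lesssim\lambda^{3/2}\theta_\lambda^\alpha\lambda_2^s\|G_{\lambda_2}\|\,\|F\|_{Y_\alpha}.\tag{4.8}$$
For high-high pieces this is Bernstein's inequality. For low-high pieces, (2.1) gives
$$\|\varrho_\lambda F_{\lambda_1}\|_{L^\infty}\lesssim\lambda_1^{3/2+s}(\lambda/\lambda_1)^\mu\theta_\lambda^\alpha\|F\|_{Y_\alpha},$$
and the sum over $\lambda_1$ converges because $\mu<\frac12+s$.

The pieces in which $G$ is the low input are bounded through $\sum_\nu\nu^{-1}\|G_\nu\|_{L^\infty}\lesssim\|G\|_{H^1}$. Altogether,
$$\||D|^{-1}\mathcal Q(F,G)\|_{Y_\alpha}\lesssim\|F\|_{Y_\alpha}\|G\|_{H^1}.\tag{4.9}$$

Theorem 3.2 gives $\|w\|_{Y_0}\lesssim\varepsilon_1$. Regard $U=Lw+|D|^{-1}\mathcal Q_1(U,U)$ as a linear equation for the first argument. By (4.3) and (4.9), its Neumann series converges both in $L^2$ and in $Y_0$. So $\|U\|_{Y_0}\lesssim\varepsilon_1$. Now (4.6) follows from (4.8), since $N\eta$ is large.

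Next, suppose that both inputs satisfy the first bound in (4.7). By Lemma 2.2, the norm $[\,\cdot\,]_{2\mu-1}^*$ of $P_\lambda(\mathcal Q-\mathcal Q^>)$ is
$$\lessapprox\varepsilon_1^2\Big(\lambda^{3/2}\theta_\lambda+\lambda^{1+s}\sum_{\nu\le\lambda}\nu^{1-\delta}\theta_\nu\Big)\lessapprox\varepsilon_1^2\lambda^{3/2}\theta_\lambda^{1-\delta}.\tag{4.10}$$
By (3.5), this applies to $Lw$, and so does (4.6). Hence $\||D|^{-1}\mathcal Q_1(Lw,Lw)\|_{Y_\mu}\lessapprox\varepsilon_1^2$. A Neumann series for
$$E=|D|^{-1}\mathcal Q_1(Lw,Lw)+|D|^{-1}\mathcal Q_1(E,U+Lw)$$
gives $\|E\|_{Y_\mu}\lessapprox\varepsilon_1^2$. With (2.3), this proves the first bound in (4.7). The second then follows from (4.10) and (4.6). ∎

Define the control parameters
$$b(t)=\sum_\lambda(\lambda^{-1}+\lambda)\|U_\lambda\|_{L^\infty},\qquad b_z(t)=\sum_{T^{-2/3}\le\nu\le T^\eta}\nu^{-1}\|\Omega_zw_\nu\|_{L^\infty}.$$
Thus $\|\psi\|_{W^{2,\infty}}+\|\mathcal RU\|_{W^{1,\infty}}\lesssim b$.

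**Lemma 4.2.** *We have*
$$b\lessapprox\varepsilon_1T^{-\mu},\qquad\|E\|_{H^N}\lessapprox\varepsilon_1^2T^{-1/2},\qquad\|E\|_{W^{1,\infty}}+\sum_\lambda\lambda^{-1}\|\mathcal N_\lambda\|_{L^\infty}\lessapprox\varepsilon_1^2T^{-2\mu+\delta},\tag{4.11}$$
$$\int_T^{2T}(b^2+b_z^2)\,dt\lesssim\varepsilon_1^2T^{-1/3-\gamma/2}\qquad\text{for }|z|\le c_*T^{1/3}.\tag{4.12}$$

*Proof.* In the $L^\infty$ norms, frequencies above $T^\eta$ are negligible by (4.5). Thus (4.11) follows from (4.7), (2.3) and the tame bound $\|P_{\ge1}E\|_{H^N}\lesssim b\varepsilon_1$. The same estimates show that $E$ contributes $\lessapprox\varepsilon_1^2T^{-1}$ to $b$.

For $w$, let $\vartheta=\mu/(2-\mu)$, and cut $[T,2T]$ into about $T^\vartheta$ intervals of length $\tau_0=T^{1-\vartheta}$. On each one, use Duhamel's formula from the left endpoint. By (3.6), (3.8) and (4.7),
$$\lambda^{-1}\|\Omega_zw_\lambda\|_{L^2L^\infty}\lessapprox\varepsilon_1\lambda^{s-\mu/2}(\tau_0^{1/2}/T)^\mu+\varepsilon_1^2\lambda^{1/2}\tau_0T^{-1+\delta}.$$
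Sum over $\lambda\le T^\eta$, square, and sum over the intervals. The result is $\lessapprox\varepsilon_1^2T^{-\vartheta+2\delta}$, and $\vartheta\ge\frac13+\frac89\gamma$. ∎

### 4.3. Energy estimates

Let
$$\mathcal E=\sum_{j\in\{0,N\}}\int\big(g^{ab}\,\partial^j\partial_ah\cdot\partial^j\partial_bh+4|\partial^jk|^2\big)dx\approx\|U\|_{H^N}^2.$$
Here $\partial^j$ is the full tensor of derivatives of order $j$, and the remaining contractions are Euclidean.

**Lemma 4.3.** *For $t\in[T,2T]$, we have $|\mathcal E(t)-\mathcal E(T)|\lesssim\varepsilon_1^3T^{-\delta_1}$.*

*Proof.* **Step 1. The cubic part.** Let $\mathsf D=\partial_t-\beta\cdot\partial$. By (4.1),
$$\mathsf D\partial_ah=-2n\partial_ak+r_a,\qquad\mathsf Dk=-\tfrac12ng^{ab}\partial_a\partial_bh+r_0.$$
Schematically,
$$r=UU+(1+\psi)\partial^2(n,\beta),\qquad\partial^2(n,\beta)=\mathcal R(UU)+\mathcal R\big(\psi\,\partial^2(n,\beta)\big).$$
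Since $\partial(n,\beta)$ is a component of $E$, tame product estimates give
$$\|\partial^2(n,\beta)\|_{H^N}\lesssim b\varepsilon_1,\qquad\|\psi\,\partial^2(n,\beta)\|_{H^N}\lesssim(b^2+\|\partial E\|_{L^\infty})\varepsilon_1.$$

In $\mathcal E'$ the top order terms form a divergence. After integrating by parts, we are left with terms $\int\partial^{j_1}U\,\partial^{j_2}U\,\mathcal R\partial^jU$ with $j_1+j_2=j$, and with terms containing an additional factor $\psi$. Replacing $U$ by $Lw$ in the former, we obtain
$$\mathcal E'=\mathcal T+O\big((b^2+\|E\|_{W^{1,\infty}})\varepsilon_1^2+b\|E\|_{H^N}\varepsilon_1\big).$$
By (4.11), the error is $\lessapprox\varepsilon_1^4T^{-1/2-\mu+\delta}$, which is acceptable.

The form $\mathcal T$ is trilinear in $(w,\bar w)$ and rotation invariant. Its dyadic pieces satisfy the hypotheses of Lemma 2.4 with $M=\langle\Lambda\rangle^{2N}$. The pieces with lowest frequency $\nu$ add up to $O(\|w_\nu\|_{L^\infty}\varepsilon_1^2)$. Since $\|w_\nu\|_{L^\infty}\lesssim\varepsilon_1\min\{\nu^{2-\delta},\nu^{3/2-N}\}$, we may restrict to $T^{-2/3}\le\nu\le T^\eta$.

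**Step 2. Diagonalization.** Let $\mathrm{Op}$ be the paradifferential quantization. We use its standard calculus [M] for symbols that are homogeneous in $\xi$ and Lipschitz in $x$. Products and adjoints are given by the principal symbols, up to errors of one order lower that are controlled by the $W^{1,\infty}$ norms.

Let $\varpi=(g^{ab}\omega_a\omega_b)^{1/2}$. Paralinearize (4.1) and commute with $\mathbb P$. Up to errors $O(b\varepsilon_1)$ in $H^N$, the pair $(\mathrm{Re}\,w,\mathrm{Im}\,w)$ solves the paradifferential perturbation of the flat system with symbol
$$i\beta\cdot\xi+n|\xi|\begin{pmatrix}0&-1\\ \varpi^2&0\end{pmatrix}.$$
Put $\tilde w=w+\mathrm{Op}(\varpi-1)\mathrm{Re}\,w$. Since $|\partial_t\varpi|\lesssim b$, we get
$$\partial_t\tilde w=i|D|\tilde w+i\,\mathrm{Op}(\mathsf p)\tilde w+O_{H^N}(b\varepsilon_1),\qquad\mathsf p=(n\varpi-1)|\xi|+\beta\cdot\xi.\tag{4.13}$$
The symbol $\mathsf p$ is real and scalar, with $W^{1,\infty}$ norm $O(b)$. Also $\|\tilde w-w\|_{H^N}\lesssim b\varepsilon_1$. So we may replace $w$ by $\tilde w$ on the two highest legs of $\mathcal T$, at a cost $O(b^2\varepsilon_1^2)$.

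**Step 3. The correction.** Apply Lemma 2.4 with $\phi_0=T^{-1/6}$. The signs in $\Phi$ are $+$ for $w,\tilde w$ and $-$ for their conjugates. Let $\mathcal T^\flat,\mathcal T^\sharp$ be the resulting forms.

Using Lemma 2.3 with $\Omega_z$ on the two high legs, we get $|\mathcal T^\sharp|\lessapprox b\varepsilon_1^2$. Up to the errors above, $(\mathcal E+\mathcal T^\sharp)'$ consists of the following terms.

(i) The term in which $\mathcal N_\nu$ replaces the low leg. With the same placement of $\Omega_z$, it is $\lessapprox\varepsilon_1^2\sum\nu^{-1}\|\mathcal N_\nu\|_{L^\infty}$. This is acceptable by (4.11).

For the other terms we put $\Omega_z$ on the low leg and on one high leg. The bounds are then to be averaged in $z$ on a scale $\lesssim T^{1/6}$.

(ii) The term $\mathcal T^\flat$. It is $\lessapprox T^{-1/3}b_z\varepsilon_1^2$.

(iii) The terms produced by the error in (4.13). They are $\lessapprox bb_z\varepsilon_1^2$.

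(iv) The terms produced by $\mathrm{Op}(\mathsf p)$. If $\Lambda\lesssim T^\eta$, they obey the bound in (iii). The same is true if the high legs have equal signs, because $m^\sharp$ then gains $1/\Lambda$.

In the remaining case the form is a superposition of terms
$$\langle\Lambda\rangle^{2N}\nu^{-1}\langle\mathcal A\tilde w,\tilde w\rangle,\qquad\mathcal A=M_1(D)\,a\,\Omega_zM_2(D).$$
Here $a$ is a translate of a component of $\Omega_{\pm z}w_\nu$ or of its conjugate, and $M_1,M_2$ are translated cutoffs to frequency $\approx\Lambda$. The contributions of the two high legs combine into $i(\mathcal A\,\mathrm{Op}(\mathsf p)-\mathrm{Op}(\mathsf p)^*\mathcal A)$.

On $L^2$ functions of frequency $\approx\Lambda$, the operators $\mathrm{Op}(\mathsf p)^*-\mathrm{Op}(\mathsf p)$ and $[D/|D|,\mathrm{Op}(\mathsf p)]$ are $O(b)$. Moreover,
$$\|[M_l,\mathrm{Op}(\mathsf p)]\|\lesssim\langle y\rangle b,\qquad\|[a,\mathrm{Op}(\mathsf p)]\|\lesssim b\|\partial a\|_{L^\infty},\qquad\|[\Omega_z,\mathrm{Op}(\mathsf p)]\|\lesssim|z|b.$$
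The last bound follows by differentiating $\Omega_{\tau z}\mathrm{Op}(\mathsf p)\Omega_{-\tau z}$ in $\tau$. Summing over $\Lambda$ by Cauchy–Schwarz, we find that (iv) is $\lessapprox T^{1/6}bb_z\varepsilon_1^2$.

By (4.12), the time integrals of (ii)–(iv) are $\lessapprox\varepsilon_1^3(T^{-\gamma/4}+T^{-1/6})$. This proves the lemma. ∎

### 4.4. Treatment of the cubic terms

We call $F$ *quadratically small* if
$$[F_\lambda]^*_{2\mu-1}\lessapprox\varepsilon_1^2\lambda^{1/2-2\delta}\theta_\lambda^{1-\delta}\qquad\text{for }\lambda\lesssim T^\eta.$$
By (4.7), $E$ and $|D|^{-1}\mathcal N$ are quadratically small. So is any product $\psi\psi$. This follows from Lemma 2.2 and $[\psi_\lambda]_\mu^*\lessapprox\varepsilon_1\lambda^{s-1}$, with frequencies above $T^\eta$ handled as in (4.6).

**Lemma 4.4.** *Let $F$ be quadratically small. Consider a sum of bilinear pieces with inputs $F$ and $\mathcal RU$ and with frequencies $\lesssim T^\eta$. Suppose that their symbols are regular of size $\lessapprox1$, except that low-high pieces with high input $F$ may have size $\lambda/\nu$. Then the sum has norm $\lesssim\varepsilon_1^3T^{-1-\gamma/2}$ in $Z(t)$.*

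*Proof.* Apply Lemma 2.2 with exponents $\mu$ and $2\mu-1$. It gains at least $\theta_\nu^{\mu+\gamma}$. We omit the factor $\varepsilon_1^3$.

The high-high pieces contribute to $\|\varrho_\lambda P_\lambda(\cdot)\|$ an amount
$$\lessapprox\lambda^{3/2}\theta_\lambda^{\mu+\gamma}\sum_\Lambda\Lambda^{1-3\delta}\theta_\Lambda^{1-\delta}\lesssim\lambda^{3/2}\theta_\lambda^{\mu+\gamma}T^{-1+3\delta}.$$
The low-high pieces contribute
$$\lessapprox\sum_{\nu\le\lambda}\Big(\lambda^s\nu^{2-2\delta}\theta_\nu^{1+\mu+\gamma-\delta}+\nu^{1-\delta}\theta_\nu^{\mu+\gamma}\lambda^{3/2-2\delta}\theta_\lambda^{1-\delta}\Big)\lesssim\lambda^{s+2-2\delta}\theta_\lambda^{1+\mu+\gamma-\delta}.$$
Inserting these bounds in (3.4) gives $\lessapprox T^{-1-\gamma+3\delta}$. ∎

### 4.5. The weighted estimate

**Lemma 4.5.** *For $t\in[T,2T]$,*
$$\|\mathcal W(t)^{-1}w(t)-\mathcal W(T)^{-1}w(T)\|_Z\lesssim\varepsilon_1^2T^{-\delta_1}.$$

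*Proof.* For $T<T_0$, this follows from (3.4) and Lemma 4.1. Let $T\ge T_0$. We call a term *negligible* if its $Z(t)$ norm is $\lesssim\varepsilon_1^2T^{-1-\delta_1}$. It suffices to construct $v$ on $[T,2T]$ such that
$$\|v-w\|_{Z(t)}\lesssim\varepsilon_1^2T^{-\delta_1},\qquad(\partial_t-i|D|-iV)v\ \text{ is negligible}.\tag{4.14}$$

The term $\mathcal Q_2^>$ is negligible by (4.6) and (3.4). In the other pieces of $\mathcal N$, write $U=Lw+E$. Lemma 4.4 disposes of the high-high pieces containing $E$ and of the low-high pieces with high input $E$. Steps 1–3 treat the remaining pieces.

**Step 1. High-high pieces of $\mathcal Q_2(Lw,Lw)$.** At output frequency $\lambda$, their weighted norm is $\lessapprox\varepsilon_1^2\lambda^{3/2}\theta_\lambda$. By (3.4), the frequencies $\lambda\le T^{-1+\delta/4}$ contribute $\lessapprox\varepsilon_1^2T^{-1-\delta/2}$.

For the other $\lambda$ we have $\theta_\lambda\le T^{-\delta/4}$, and we apply Lemma 2.4 with $\phi_0=\theta_\lambda^{1/2}$. The part $m^\flat$ gains a factor $\theta_\lambda$. With $\Omega_z$ on both inputs, it contributes
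$$\lessapprox\varepsilon_1^2\sum_\lambda\lambda^{1+\delta}\theta_\lambda^{2-\mu}\lesssim\varepsilon_1^2T^{-1-\delta}.$$

Let $\mathcal B_1$ be the bilinear expression with symbol $m^\sharp$. With the same placement of $\Omega_z$,
$$[P_\lambda\mathcal B_1]^*_{2\mu-1}\lessapprox\varepsilon_1^2\lambda^{1/2}\theta_\lambda^{1-\delta}.\tag{4.15}$$
Adding $\mathcal B_1$ to $w$ cancels the rest of these pieces. It also creates terms in which one input is $\mathcal N$ or $\bar{\mathcal N}$. For those, put $\Omega_z$ on the other input and on the output, and use (2.2). By Lemma 2.2 and (4.7), their weighted norm is $\lessapprox\varepsilon_1^3\lambda^{1/2}\theta_\lambda^{\mu+\gamma}T^{-1+\delta}$. Their $Z(t)$ norm is therefore
$$\lessapprox\varepsilon_1^3T^{-1}\sum_{\lambda>T^{-1+\delta/4}}\theta_\lambda^{\gamma-\delta}\lesssim\varepsilon_1^3T^{-1-\gamma\delta/8}.$$

**Step 2. Low-high pieces with high input $L_-\bar w$.** Here $|\Phi|\approx\lambda$. If the low input is $Lw$, divide the symbol by $-i\Phi$. This defines a correction $\mathcal B_2$ with regular symbols of size $1/\nu$. It cancels these pieces, and its errors are covered by Lemma 4.4 with $F=|D|^{-1}\mathcal N$ or its conjugate.

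If the low input is $E$, Lemma 4.4 leaves only the second term of (4.4), with coefficient
$$n(g^{-1}-I)+\mathbb Ph=-h^\perp+\psi\psi,\qquad h^\perp=h-\mathbb Ph.$$
The part $\psi\psi$ is again covered by Lemma 4.4. The part $h^\perp$ is cancelled by
$$\mathcal B_3=-\frac14\sum_{\lambda\le T^\eta}\big(P_{\le2^{-10}\lambda}h^\perp_{ab}\big)\frac{D_aD_b}{|D|^2}\bar w_\lambda.$$
Indeed, $\partial h^\perp$ and $\partial_th^\perp=(1-\mathbb P)(-2nk+\mathcal L_\beta g)$ both have the form $\mathcal RE$. Hence Lemma 4.4 covers all other terms of $(\partial_t-i|D|)\mathcal B_3$.

As in (4.10), $\mathcal B_2$ and $\mathcal B_3$ satisfy (4.15). So $\mathcal B=\mathcal B_1+\mathcal B_2+\mathcal B_3$ is quadratically small. By (3.4), $\|\mathcal B\|_{Z(t)}\lessapprox\varepsilon_1^2T^{-\delta}$.

**Step 3. Low-high pieces with high input $L_+w$.** These are paraproducts applied to $w$.

By (4.4), the pieces with $\nu\le\nu_0$ add up to $iVw$ plus regular paraproducts with $F=U_\nu$ and $M=1+T^{-4c}/\nu$. By Lemma 3.3(1), the latter have total norm
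$$\lesssim\varepsilon_1T^cT^{-4c}\nu_0^{1-\delta}\le\varepsilon_1T^{-1-c}.$$

Now let $\nu>\nu_0$, so that $\theta_\nu\le T^{-c}$. If the low input is $E_\nu$, the paraproduct satisfies $|A|_{2\mu-1}\lessapprox\varepsilon_1^2T^{-1+\delta}$. It is negligible by Lemma 3.3(2), because $\delta\ll c\gamma$.

Let $H_\nu$ be the paraproduct with low input $Lw_\nu$, and let $\mathcal K_0=iV+\sum_{\nu>\nu_0}H_\nu$. By Lemma 4.4, $\mathcal K_0\mathcal B$ is negligible. We have thus shown that $v_0=w+\mathcal B$ solves
$$(\partial_t-i|D|)v_0=\mathcal K_0v_0+F_0,\qquad F_0\text{ negligible}.$$

**Step 4. Removal of the $H_\nu$.** Apply Lemma 2.4 to $H_\nu$ with $\phi_0=\theta_\nu^{1/2}$. Let $S_\nu$ be the operator with symbol $m^\sharp$. It is a sum of $O(\log T)$ paraproducts, and
$$[\partial_t-i|D|,S_\nu]=-H_\nu+R_\nu.$$
The operator $R_\nu$ consists of the part $m^\flat$, and of $S_\nu$ with $w_\nu$ replaced by $\mathcal N_\nu$. By (3.5) and (4.7),
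$$|S_\nu|^+_\mu\lessapprox\varepsilon_1T^\delta,\qquad|R_\nu|_{2\mu-1}\lessapprox\varepsilon_1T^{-1+\delta}.$$
The operator $\mathcal K_0$ is a sum of regular paraproducts $A_{\nu'}$ with $|A_{\nu'}|_\mu\lessapprox\varepsilon_1\nu'^{1-\delta}$. Also $\sum_{\nu'}\theta_{\nu'}\nu'^{1-\delta}\lesssim T^{-1+\delta}$. Lemma 3.3 therefore gives, on $Z(t)$,
$$\|S_\nu\|\lesssim\varepsilon_1T^{-c\gamma/2},\qquad\|R_\nu\|+\sum_{\nu'\le\nu}\big(\|S_\nu A_{\nu'}\|+\|A_{\nu'}S_\nu\|\big)\lesssim\varepsilon_1T^{-1-c\gamma/2}.\tag{4.16}$$

List the scales above $\nu_0$ in decreasing order as $\nu_1>\dots>\nu_J$, so that $J\lesssim\log T$. Define
$$v_j=(1+S_{\nu_j})v_{j-1},\qquad\mathcal K_j=\mathcal K_{j-1}-H_{\nu_j}.$$
Then $(\partial_t-i|D|)v_j=\mathcal K_jv_j+F_j$, where
$$F_j=(1+S_{\nu_j})F_{j-1}+\big(R_{\nu_j}+S_{\nu_j}\mathcal K_{j-1}-\mathcal K_jS_{\nu_j}\big)v_{j-1}.$$
Because of the ordering, $\mathcal K_{j-1}$ and $\mathcal K_j$ contain only scales $\le\nu_j$. So (4.16) applies, and $F_J$ is negligible. Since $\mathcal K_J=iV$, the function $v=v_J$ satisfies (4.14). ∎

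## 5. Proof of Theorem 1.2

### 5.1. Choice of the weight

Define $p$ by $3/p=3-\delta/2$, and write $\lambda_-=\min\{\lambda,1\}$.

For $Q\in\mathcal D_{\lambda_-}$, let $c_Q=\|P_\lambda(f+f')\|_{L^2(Q)}$. By Bernstein's inequality,
$$A_\lambda:=\|c_Q\|_{\ell^q}\lesssim\varepsilon(\lambda^{1/2-\delta/2}+\lambda^{3\mu_0/2}).$$
Let $\mathfrak m_\lambda$ give mass $(c_Q/A_\lambda)^q$ to the centre of $Q$. For this measure, $\rho_{\lambda_-}^2\lesssim(A_\lambda/c_Q)^q$ on $Q$. Since $2-q\mu_0=q$, we get $\|\rho_{\lambda_-}^{\mu_0}P_\lambda(f+f')\|\lesssim A_\lambda$.

Let $\mathfrak m_*$ be the probability measure whose mass $c_j$ at $y_j$ is proportional to $\|\langle x-y_j\rangle^{\mu_0}f_j\|$. For this measure, Cauchy–Schwarz and the concavity of $r\mapsto r^{\mu_0}$ give
$$\rho_{\lambda_-}^{2\mu_0}\Big|\sum_jP_\lambda f_j\Big|^2\le\sum_jc_j^{-1}\langle\lambda_-(x-y_j)\rangle^{2\mu_0}|P_\lambda f_j|^2.$$
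Splitting $f_j$ at $|x-y_j|=1/\lambda_-$ shows that
$$\|\langle\lambda_-(x-y_j)\rangle^{\mu_0}P_\lambda f_j\|\lesssim\lambda_-^{\mu_0}\|\langle x-y_j\rangle^{\mu_0}f_j\|.$$

Finally, let $\mathfrak m$ be the probability measure proportional to $\mathfrak m_*+\sum_\lambda\langle\log\lambda\rangle^{-2}\mathfrak m_\lambda$. Then
$$\|\rho_{\lambda_-}^{\mu_0}P_\lambda w_0\|\lesssim\varepsilon\langle\log\lambda\rangle(\lambda^{1/2-\delta/2}+\lambda^{3/2}).$$
For $\lambda\ge1$, Hölder's inequality and the $H^N$ bound yield $\|\rho_1^\mu P_\lambda w_0\|\lesssim\varepsilon\lambda^{-2}$. By (3.4) with $T=1$, we conclude that $\|w_0\|_{Z(1)}\lesssim\varepsilon$.

### 5.2. Uniform estimates

Lemma A.1 provides a local solution, which continues as long as $\|U\|_{H^N}$ stays small. We first check that the norms in (4.5) are continuous in time.

Regard each $\mathcal Q(U,U)$ as a linear operator in its lower-frequency input. By (4.8) with $T=1$ and its unweighted analogue, (4.2) becomes a linear equation for $w$. This equation is a bounded perturbation of the free one, both on $L^2$ and on $L^2\cap Y_0$. Hence $w$ and $U$ are bounded in $Y_0$, locally in time. By (4.8) and (3.4), $\mathcal N-iVw$ is locally bounded in $Z(t)$. So $w$ is continuous in $X$, and $\mathcal W^{-1}w$ is continuous in $Z$.

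Take $\varepsilon_1=C_1\varepsilon$ and assume (4.5). Sum Lemmas 4.3 and 4.5 over dyadic $T$, and use $\|w\|_X\lesssim\|w\|_{Z(t)}$. This bounds the left side of (4.5) by $C(\varepsilon+\varepsilon_1^{3/2})$. That is at most $\varepsilon_1/2$ if $C_1$ is large and $\varepsilon_0$ is small.

Hence the solution exists for all $t\ge1$ and satisfies (1.6). The hypothesis (1.8) is invariant under time reversal, so the same holds in the past.

### 5.3. Decay and scattering

The decay (1.7) is the bound on $b$ in (4.11). By Lemma 4.5, $\mathcal W(t)^{-1}w(t)$ converges in $Z\subset X$. By Lemma 3.1, $e^{-i\Psi_0(t,D)}w(t)$ converges in $X$. It is bounded in $H^N$, so it also converges in $H^{N-1}$.

### 5.4. Geodesic completeness

Consider a future causal geodesic. Write its tangent as $\mathsf e(e_0+g^{-1/2}v)$, where $e_0$ is the unit normal and $v\in\mathbb R^3$ has $|v|\le1$. The affine parameter is $\int n\,\mathsf e^{-1}dt$, so it suffices to bound $\mathsf e$.

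The geodesic equations give $\dot x=v+O(b)$ and $\dot v=O(b)$, together with
$$\frac d{dt}\log\mathsf e=nk(g^{-1/2}v,g^{-1/2}v)-g^{-1/2}v\cdot\partial n=\tfrac12\mathrm{Im}\,w(v,v)+O(b^2+\|E\|_{L^\infty}).$$
The error is integrable by (4.11). On $[T,2T]$, let $\phi=T^{-1/6}$ and $\Pi=I-\omega\otimes\omega$, and set
$$m_v(\xi)=\frac{\Pi v\otimes\Pi v}{1+\phi^2+v\cdot\omega},\qquad G(t,x,v)=m_v(D):(i|D|)^{-1}w.$$

For $|v|\le\frac12$, the symbol $m_v$ is uniformly smooth on the sphere. For $|v|\ge\frac12$, decompose dyadically in $d=\phi+\angle(\omega,-v)$. On each part the denominator is $\gtrsim d^2$, and $|\Pi v|\lesssim d$. So at frequency $\lambda$, both $m_v$ and $d^2\partial_vm_v$ are bump functions adapted to a box of dimensions $\lambda\times\lambda d\times\lambda d$. It follows that, on $L^\infty$,
$$\|m_v(D)P_\lambda\|\lesssim\log2T,\qquad\|\partial_vm_v(D)P_\lambda\|\lesssim\phi^{-2}.$$

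Since $w$ is transverse,
$$(\partial_t+v\cdot\partial)G=w(v,v)-\phi^2m_v(D):w+m_v(D):(i|D|)^{-1}\mathcal N.$$
Along the geodesic we therefore have $|G|\lessapprox b$ and
$$\Big|w(v,v)-\frac{dG}{dt}\Big|\lessapprox T^{-1/3}b+T^{1/3}b^2+\sum_\lambda\lambda^{-1}\|\mathcal N_\lambda\|_{L^\infty}.$$
By Lemma 4.2, $\log\mathsf e$ varies by $\lessapprox\varepsilon T^{-\gamma/4}$ on $[T,2T]$. Thus $\mathsf e$ is bounded, and the geodesic is future complete. The past is treated in the same way.

Causal curves have bounded coordinate speed, so every slice is a Cauchy surface. A timelike geodesically complete spacetime has no proper extension. Our solution is therefore the maximal development, and Theorem 1.2 is proved. ∎

## 6. Proof of Theorem 1.1

We first pass to harmonic coordinates $x+\chi(x)$. They are determined by
$$g_0^{ab}\partial_a\partial_b\chi^l-\Gamma^a\partial_a\chi^l=\Gamma^l.$$
A Neumann series for $\Delta\chi\in H^N$ gives a solution with $\|\partial^2\chi\|_{H^N}+\|\partial\chi\|_{L^6\cap L^\infty}\lesssim\varepsilon$. So $x+\chi$ is a diffeomorphism of $\mathbb R^3$. Since $\mathrm{Ric}(g_0)$ and $\nabla k_0$ are tensors, (1.5) holds in the new coordinates with $C\varepsilon$ in place of $\varepsilon$.

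Quadratic expressions in $(\partial g_0,k_0)$ are $O(\varepsilon^2)$ in $L^1\cap L^\infty$. Hence $g_0^{ab}\partial_a\partial_bg_0$ and $\partial k_0$ are $O(\varepsilon)$ in $L^p\cap L^2$. The Calderón–Zygmund inequality and another Neumann series give $\|\partial^2g_0\|_{L^p}\lesssim\varepsilon$.

Thus $\|\partial w_0\|_{L^p}\lesssim\varepsilon$. Theorem 1.2 applies with $f=w_0$ and any fixed $\mu_0\in(\max\{\frac12,\sigma\},1)$. ∎

## Appendix A. Local theory and initial data

Let $\mathcal H^j=\{f\in L^6:\partial f\in H^j\}$.

**Lemma A.1.** *A small solution $(h,k)\in\mathcal H^N\times H^N$ of (1.2)–(1.3) launches a unique small solution of (1.1)–(1.3) on a unit time interval. Moreover, $(h,k,n-1,\beta)$ is continuous in time with values in $\mathcal H^N\times H^N\times\mathcal H^{N+1}\times\mathcal H^{N+1}$.*

*Proof.* This is the argument of Andersson and Moncrief [AM], given there for compact slices. In (4.1), replace $R_{ij}$ by $R_{ij}-\frac12(\nabla_i\Gamma_j+\nabla_j\Gamma_i)$, whose principal part is $-\frac12g^{ab}\partial_a\partial_bg_{ij}$.

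On $\mathbb R^3$, the operator $\Delta^{-1}$ maps $\partial H^{j+1}+(L^{6/5}\cap H^j)$ into $\mathcal H^{j+1}$. So the equations for $n$ and $\beta$ are solved by Neumann series. For $j=N-1$ and $j=N$, the solution $(n-1,\beta)\in\mathcal H^{j+1}$ is a Lipschitz function of small $(h,k)\in\mathcal H^j\times H^j$.

The evolution of $(\partial h,k)$ is then symmetrizable hyperbolic, with the energy $\mathcal E$, and its remaining terms lose no derivatives. The usual iteration is bounded at level $N$ and contracts at level $N-1$.

It remains to propagate the constraints. Put
$$A=\mathrm{tr}_gk,\qquad F=R+A^2-|k|^2-\nabla_i\Gamma^i,\qquad G_i=\nabla_iA-2\nabla^jk_{ij}.$$
The local computation in [AM] gives
$$\mathsf DA\simeq nF,\qquad\mathsf DF\simeq n\Delta_gA,\qquad\mathsf D\Gamma\simeq nG,\qquad\mathsf DG\simeq n\Delta_g\Gamma.$$
Here $\simeq$ means equality modulo bounded multiples of $A,\partial A,\Gamma,\partial\Gamma,F,G$. These quantities lie in $L^2$ and vanish initially. By the energy estimate they vanish identically. ∎

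**Lemma A.2.** *Every small complex TT tensor $w_0\in H^N$ is the radiative part of a unique small solution $(h,k)\in\mathcal H^N\times H^N$ of (1.2)–(1.3). It satisfies $\|(\partial h,k)\|_{H^N}\lesssim\|w_0\|_{H^N}$.*

*Proof.* The map $S\mapsto(\mathrm{tr}\,S,S\omega)$ is an isomorphism from the orthogonal complement of the TT space onto $\mathbb R\times\mathbb R^3$. Hence (1.2)–(1.3) are equivalent to the equations of §4.1 that express $(1-\mathbb P)(h,k)$ through terms that are at least quadratic. With $\mathbb Ph=|D|^{-1}\mathrm{Re}\,w_0$ and $\mathbb Pk=\frac12\mathrm{Im}\,w_0$ prescribed, these equations define a contraction by (4.3). ∎
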